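\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ent}{\mathsf{s}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\begin{document}

\title{Divergence of the Bulk Viscosity in Anharmonic Oscillator Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the bulk viscosity of a one-dimensional Hamiltonian chain whose springs have bounded stiffness. Simulations and mode-coupling theory indicate that this coefficient is generally infinite. We prove its divergence from the equations of motion, without noise and without any assumption about ergodicity or the number of conserved quantities. The one condition is thermodynamic: $T^2c_P/c^2$ must have nonzero derivative along the adiabat, where $T$ is the temperature, $c_P$ the specific heat and $c$ the sound speed. Then either the Green-Kubo integral of the infinite chain is unbounded, or that of a ring of $N$ particles, taken up to time $MN$, is at least proportional to $M$ for almost all large dyadic $N$. The first alternative holds whenever heat transport is not ballistic. The condition is met at almost every temperature and pressure by every smooth, uniformly convex, anharmonic potential of bounded stiffness. It is also met by the cubic-plus-quartic chain, with a distant cutoff on the stiffness, for all but finitely many values of the cubic coefficient.
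\end{abstract}

\section{Introduction}

Transport in one-dimensional chains of anharmonic oscillators has resisted exact analysis for decades \cite{LLP}. Most of the effort has gone into the thermal conductivity, and much less is known about the bulk viscosity. Lee-Dadswell, Nickel and Gray \cite{LNG} simulated rings with a cubic-plus-quartic potential and concluded that the viscosity is infinite when the potential is asymmetric. Over the frequencies they could reach, its ratio to the conductivity, the bulk Prandtl number, followed a formula built from the mode-coupling amplitudes of Ernst, Hauge and van Leeuwen \cite{Ernst}. The purpose of this paper is to prove the divergence of the viscosity, under a condition on those same amplitudes.

Nonlinear fluctuating hydrodynamics has since refined the picture \cite{vB,Spohn,MS}. Generically it predicts tails $t^{-3/5}$ for the momentum current and $t^{-2/3}$ for the energy current. This would make the Prandtl number grow very slowly at low frequency. The theory is phenomenological \cite{CD}, and it postulates that length, momentum and energy are the only conserved quantities.

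A more microscopic approach began with Prosen \cite{Prosen}, who bounded diffusion constants from below using quadratically extensive charges and a light cone. Medenjak and Yoshimura \cite{MY} and Doyon \cite{Doyon1} expressed such contributions through pairs of ballistic modes, and observed that they diverge when the two velocities coincide. Doyon's bound on the viscosity is finite if only a light cone is assumed. It becomes infinite under further hypotheses on dynamical three-point functions. We know of no earlier proof that the viscosity of a deterministic chain which is not exactly solvable diverges.

The obstacle is that nobody can exclude additional, hidden, conserved quantities. They could spread the sound and heat peaks over a continuum of velocities. They could also couple to the stress so as to cancel the mode-coupling tail. We deal with both possibilities. If the stress couples to a pair of hidden quantities, their product survives many passages of sound around a ring and makes the viscosity of the ring large. (Products of exactly conserved quantities are used in a similar way in \cite{DKS}.) If it does not, the coupling is a $3\times3$ matrix fixed by thermodynamics. We show that a nonzero trace of this matrix forces a divergence for \emph{every} distribution of velocities.

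The paper is arranged as follows. The rest of this introduction gives the definitions and the result. Section 2 relates our condition to mode-coupling theory. Sections 3 and 4 develop the properties of the infinite chain that we need. Section 5 evaluates the stress correlations on a ring, section 6 completes the proof, and section 7 discusses it. Two static calculations are left to the appendices.

We set the mass and Boltzmann's constant to one and work in the Lagrange picture. The stretches $r_x$ and momenta $p_x$ obey
\begin{equation}\label{eom}
\dot r_x=p_{x+1}-p_x\,,\qquad \dot p_x=V'(r_x)-V'(r_{x-1})\,.
\end{equation}
The energy is $e_x=p_x^2/2+V(r_x)$ and the momentum current, or stress, is $\tau_x=-V'(r_x)$. We assume
\begin{equation}\label{V}
V\in C^2\,,\qquad \sup_r|V''(r)|<\infty\,,\qquad \liminf_{|r|\to\infty}V(r)/r^2>0\,.
\end{equation}
In the isobaric ensemble the sites are independent, with weight $\exp[-\beta(e_x+Pr_x)]$ and $\beta=1/T$. Averages are written $\langle\cdots\rangle$ for the infinite chain and $\langle\cdots\rangle_N$ for a ring of $N$ sites.

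Let $J_N$ be the total stress $\sum_x\tau_x$ of the ring minus its microcanonical value. By the latter we mean its conditional expectation given the totals of $r$, $p$ and $e$. The Green-Kubo viscosity at time $t$ is
\begin{equation}\label{GK}
\zeta_N(t)=\frac{\beta}{2Nt}\Big\langle\Big(\int_0^tJ_N(t')\,dt'\Big)^2\Big\rangle_N
=\frac\beta N\int_0^t\Big(1-\frac{t'}t\Big)\langle J_N(t')J_N(0)\rangle_N\,dt'.
\end{equation}
It is an average of the frequency dependent viscosity over $|\omega|\lesssim1/t$. The limit $\zeta_\infty(t)=\lim_{N\to\infty}\zeta_N(t)$ exists (Appendix A).

Let $\ell=\langle r\rangle$, let $\ent$ be the entropy per particle, and let $c^2=-(\partial P/\partial\ell)_\ent$. We define
\begin{equation}\label{Theta}
\Theta=T\left(\frac{\partial}{\partial\ell}\ln\frac{T^2c_P}{c^2}\right)_{\!\ent}.
\end{equation}

\medskip\noindent\textbf{Theorem.} \emph{Assume (\ref{V}) and $\Theta\neq0$. There is a set $\mathcal J$ of positive integers, of density one, such that at least one of the following holds.}
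\begin{enumerate}
\item[(a)] $\sup_t\zeta_\infty(t)=\infty$.
\item[(b)] \emph{There is a $\delta_0>0$ such that, for every positive integer $M$,}
\[
\liminf\,\zeta_N(MN)\ge\delta_0M\qquad(N=2^j,\ j\to\infty\text{ in }\mathcal J).
\]
\end{enumerate}
\emph{If the subtracted energy current $\hat\jmath_x=p_x(\tau_{x-1}-P)$ has zero Drude weight, then (a) holds. In every case, for any times $t_N$ with $t_N/N\to\infty$,}
\begin{equation}\label{main}
\sup_{t\le t_N}\zeta_N(t)\to\infty\qquad(N=2^j,\ j\to\infty\text{ in }\mathcal J).
\end{equation}

Equation (\ref{main}) follows at once from either alternative. The rest is proved in sections 2 to 6.

\section{The Mode-Coupling Amplitudes}

Let $a^1,a^2,a^3$ be real linear combinations of $r_0-\ell$, $p_0$ and $e_0-\langle e\rangle$ with $\langle a^ia^l\rangle=\delta_{il}$. Since $\langle\tau\rangle=P$, the part of the stress orthogonal to the conserved fields, and its coupling to pairs of them, are
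\begin{equation}
\hat\tau=\tau_0-P-\sum_i\langle\tau_0a^i\rangle a^i\,,\qquad K_{il}=\langle\hat\tau a^ia^l\rangle\,.
\end{equation}
Multiplying the weight of a site by $e^{\lambda\cdot a}$ gives $a$ the mean $\lambda+O(\lambda^2)$ and gives $\hat\tau$ the mean $\frac12\lambda\cdot K\lambda+O(\lambda^3)$. Hence $K$ is the Hessian of the pressure with respect to the means of the $a^i$.

To find its trace, regard $\ent$ and $P$ as functions of $\ell$ and the internal energy $\epsilon$, and denote derivatives by subscripts. The covariance matrix $\mathsf C$ of $(r,e)$ is minus the inverse Hessian of $\ent$. The derivative along the adiabat is $\mathcal D=\partial_\ell-P\partial_\epsilon$. Differentiating $\ent_\ell=P\ent_\epsilon$ twice, with $\ent_\epsilon=\beta$, we get
\[
\mathcal D\ent_{\mu\mu'}=\beta P_{\mu\mu'}+P_\mu\ent_{\epsilon\mu'}+P_{\mu'}\ent_{\epsilon\mu}\,,\qquad\mu,\mu'\in\{\ell,\epsilon\}\,.
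\]
Contraction with $\mathsf C$ gives $\mathcal D\ln\det\mathsf C=\beta\sum\mathsf C_{\mu\mu'}P_{\mu\mu'}-2P_\epsilon$. A mean momentum $\bar p$ enters through $\epsilon=\langle e\rangle-\bar p^2/2$ and adds $-TP_\epsilon$ to the trace. Since $\mathcal D\ln T=-P_\epsilon$ and $\det\mathsf C=T^3c_P/c^2$, we arrive at
\begin{equation}\label{trace}
\Tr K=T\,\mathcal D\ln(\det\mathsf C/T)=\Theta\,.
\end{equation}

In the notation of \cite{LNG}, the sound and heat modes contribute to the momentum current tail with amplitudes $M_{+-}=m_{+-}^2/\beta^2$ and $M_{HH}=m_{HH}^2/2\beta^2$, where
\[
\frac{m_{+-}}\ell=\frac{\gamma-1}{\ell\alpha_PT}+\mathcal D\ln c\,,\qquad
\frac{m_{HH}}\ell=\frac{\gamma-1}{\ell\alpha_P}\Big(\frac{\partial\ln y}{\partial T}\Big)_P\,.
\]
Here $\gamma$ is the ratio of specific heats, $\alpha_P$ is the expansion coefficient and $y=\ell\alpha_P/c_P$. We use the identities $(\gamma-1)/\ell\alpha_P=Tc^2y$, $(\partial T/\partial P)_\ent=Ty$ and $(\partial\ln c_P/\partial P)_\ent=-T(\partial y/\partial T)_P$. They give $m_{+-}=\ell\,\mathcal D\ln(c/T)$ and $m_{HH}=\ell\,\mathcal D\ln c_P$. Thus
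\begin{equation}
\Theta=\frac T\ell\,(m_{HH}-2m_{+-})\,.
\end{equation}
An even potential at zero pressure has $\Theta=0$. This is consistent with the finite viscosity found numerically for the pure quartic chain \cite{LNG05}.

Appendix B shows that $\Theta\ne0$ in the following two cases.
\begin{enumerate}
\item $V$ is smooth and not quadratic, $0<\inf V''\le\sup V''<\infty$, and $(T,P)$ lies outside a closed set of measure zero.
\item $V=\alpha r^3/3+r^4/4$ at $T=1$ and $P=0$, as in \cite{LNG}, and $\alpha$ lies outside a finite set. This remains true when $V$ is continued quadratically beyond any sufficiently large $|r|=r_*$, so that (\ref{V}) holds.
\end{enumerate}

\section{The Infinite Chain}

We first record the light cone. For configurations $\omega$ and $\omega'$ put
\[
d(\omega,\omega')=\sum_xe^{-|x|}\big(|r_x-r'_x|+|p_x-p'_x|\big)\,,\qquad|\omega|=d(\omega,0)\,.
\]
For an observable $f$, let $[f]$ be the least constant for which
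\[
|f(\omega)-f(\omega')|\le[f]\,d(\omega,\omega')\,(1+|\omega|+|\omega'|)\,.
\]
It is finite for the $a^i$, $\hat\tau$ and $\hat\jmath$. By (\ref{V}) the right side of (\ref{eom}) is globally Lipschitz in $d$, and it vanishes at $\omega=0$. Gronwall's inequality therefore gives a constant $v>0$ such that
\begin{equation}\label{cone}
[f(t)]\le e^{v|t|}[f]\,.
\end{equation}
Translation by $x$ sites, written $\theta_x$, multiplies $[f]$ by at most $e^{2|x|}$. Averaging over any set of sites multiplies it by at most a constant. If $f^{(R)}$ is the average of $f$ over the sites outside $[-R,R]$, then
\begin{equation}\label{trunc}
\|f-f^{(R)}\|_p\le C_p[f]e^{-R}\qquad(p<\infty)\,.
\end{equation}
We identify a ring with a periodic configuration, so that (\ref{cone}) and (\ref{trunc}) apply to it too. The ring ensembles are stationary by Liouville's theorem. Letting $N\to\infty$ shows that the infinite ensemble is stationary.

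We will have to compare observables at different wave numbers, and for this we use a martingale decomposition in the manner of Gordin \cite{Gordin}. Let $D_xf$ be the conditional expectation of $f$ given the sites $\le x$, minus that given the sites $<x$. By (\ref{trunc}), $\|D_xf\|\le C[f]e^{-|x|}$, where an unlabelled norm is that of $L^2$. Let $\mathcal M=D_0L^2$, with inner product $\langle g,g'\rangle=\langle\bar gg'\rangle$. For $f$ of mean zero with $[f]<\infty$, define
\begin{equation}\label{pi}
\pi_kf=\sum_xe^{-ikx}D_0\theta_xf\in\mathcal M\,.
\end{equation}
The orthogonality of the $D_x$ gives
\begin{equation}\label{iso}
\langle\pi_kf,\pi_kf'\rangle=\sum_xe^{-ikx}\langle\bar f\,\theta_xf'\rangle\,.
\end{equation}
The right side is invariant under time evolution, and $\pi_kg=g$ for $g\in\mathcal M$. Hence
\begin{equation}
U_k(t)\,\pi_kf=\pi_k\big(f(t)\big)
\end{equation}
defines, for each real $k$, a unitary group on the same space $\mathcal M$.

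The $a^i$ belong to $\mathcal M$ and satisfy $\dot a^i=j^i-\theta_1j^i$. Each current $j^i$ is a linear combination of translates of the $a^l$, $\hat\tau$ and $\hat\jmath$. Therefore
\begin{equation}\label{cons}
U_k(t)a^i-a^i=(1-e^{ik})\,\pi_k\!\int_0^tj^i(t')\,dt'\,,
\end{equation}
and in particular $U_0(t)a^i=a^i$. Zero Drude weight means that $t^{-1}\|\pi_0\int_0^t\hat\jmath\|\to0$ as $t\to\infty$. Appendix A shows that
\begin{equation}\label{zinf}
\zeta_\infty(t)=\frac\beta{2t}\Big\|\pi_0\!\int_0^t\hat\tau(t')\,dt'\Big\|^2.
\end{equation}

On the ring, for $k=k_n=2\pi n/N$, we put $Q_k(f)=N^{-1/2}\sum_{x=1}^Ne^{-ikx}\theta_xf$. If $f$ and $f'$ have mean zero and $[f],[f']\le e^{N/10}$, then
\begin{equation}\label{ring}
\big\langle\overline{Q_k(f)}\,Q_k(f')\big\rangle_N=\langle\pi_kf,\pi_kf'\rangle+o(1)\,.
\end{equation}
Indeed, truncating $f$ and $f'$ to the sites $|x|<N/4$ changes both sides by an exponentially small amount, and after truncation they are equal by (\ref{iso}).

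\section{Averaging over Scales}

Our aim here is to show that a conserved field of long wavelength, after a ballistic time, is still a sum of terms which have short range and long lifetime. Doyon \cite{Doyon2} obtained hydrodynamic projections of two-point functions of quantum chains by means of generalized limits. We need a statement in norm, and we get it by averaging over dyadic scales, a device familiar from Furstenberg's work on fractal measures \cite{Furstenberg}. From now on $N=2^j$.

For bounded sequences $g=(g_j)$ in $\mathcal M$ define
\[
(g,g')=\operatorname*{Lim}_{J\to\infty}\frac1J\sum_{j\le J}\langle g_j,g'_j\rangle\,,
\]
where Lim is the limit along a free ultrafilter. Discarding null sequences and completing gives a Hilbert space. On it act the unitary operators
\[
(\sigma g)_j=g_{j+1}\,,\qquad\big(\UU(\xi,s)g\big)_j=U_{\xi/N}(sN)g_j\,,
\]
and they satisfy
\begin{equation}\label{scale}
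\sigma\,\UU(\xi,s)=\UU(\xi/2,2s)\,\sigma\,.
\end{equation}
We say that $g$ has \emph{range} $\rho$ if $[g_j]\le Ce^{\rho N}$. Let $\HH$ be the closure of the sequences of finite range. It is invariant under $\sigma^{\pm1}$, and $\sigma^{-1}$ halves the range.

Suppose that $g$ has range $\rho$ and let $\rho'>\rho+v|s|$. In the series (\ref{pi}) for $U_k(sN)g_j$, the terms with $|x|>\rho'N$ have an exponentially small sum, uniformly in $k$. What remains has finite range, so $\UU(\xi,s)$ preserves $\HH$. It is also a trigonometric polynomial in $k$, of degree at most $\rho'N$, bounded by $\|g_j\|+o(1)$. Bernstein's inequality states that differentiating such a polynomial multiplies its supremum by at most its degree. Consequently $\UU(\xi,s)g$ is smooth in $\xi$, and
\begin{equation}\label{bern}
\|\partial_\xi^m\UU(\xi,s)g\|\le(\rho')^m\|g\|\,.
\end{equation}
It follows that $\UU(\xi,s)$ is strongly continuous in $\xi$ on $\HH$.

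Now consider the closed subspace
\[
\HH_0=\{q\in\HH:\ \sigma q=q\,,\ \ \UU(0,1)q=q\}\,,
\]
which contains the constant sequences $a^i$. By (\ref{scale}) its elements are fixed by $\UU(0,s)$ for every $s$ in the set $\mathbb D$ of dyadic rationals. If $g$ approximates $q\in\HH_0$, then $\sigma^{-m}g$ approximates it equally well. Thus $q$ is a limit of sequences of arbitrarily small range. Applying (\ref{bern}) to these sequences and to their differences, we find that it holds for $q$ with $\rho'=v|s|$.

Let $s$ be an integer power of 2, let $q\in\HH_0$, and put $G(s)q=\partial_\xi\UU(\xi,s)q|_{\xi=0}$. Divide the identity
\[
\UU(\xi,2s)q-q=[1+\UU(\xi,s)]\,[\UU(\xi,s)q-q]
\]
by $\xi$ and let $\xi\to0$. Combining the result with (\ref{scale}) we obtain
\begin{equation}\label{key}
\sigma G(s)q=\tfrac12G(2s)q=\tfrac12[1+\UU(0,s)]\,G(s)q\,.
\end{equation}
Since $\sigma$ is unitary, the mean of the two vectors $G(s)q$ and $\UU(0,s)G(s)q$ is as long as each of them. They must therefore be equal. Then (\ref{key}) gives $\sigma G(s)q=G(s)q$ and $G(2s)q=2G(s)q$. Hence $G(s)=isA$, where $A$ is an operator from $\HH_0$ \emph{into itself} with $\|A\|\le v$.

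For $h=2^{-m}$, Taylor's formula and (\ref{bern}) now give $\|\UU(\xi,h)q-e^{i\xi hA}q\|\le C\xi^2h^2\|q\|$ on $\HH_0$. Adding $s/h$ such errors and letting $h\to0$, we conclude that
\begin{equation}\label{euler}
\UU(\xi,s)q=e^{i\xi sA}q\in\HH_0\qquad(q\in\HH_0,\ s\in\mathbb D)\,.
\end{equation}
Negative $s$ are obtained by inversion.

Write $a^i(\xi,s)=U_{\xi/N}(sN)a^i$. Equation (\ref{euler}) says that, as an element of $\HH$, this depends only on $\xi s$ and is conserved at zero wave number. That is, for $\xi\in2\pi\mathbb D$, $s\in\mathbb D$ and $h=2^{-m}$ with $m\ge0$, the two quantities
\begin{equation}\label{local}
\|a^i(\xi,s)-a^i(\xi s/h,h)\|\,,\qquad\|U_0(hN)a^i(\xi,s)-a^i(\xi,s)\|
\end{equation}
have zero mean square over $j$. This is true for every ultrafilter, so the ordinary Ces\`aro means tend to zero. A nonnegative sequence with this property tends to zero along a set of density one. Applying this to a weighted sum of the countably many quantities (\ref{local}), we obtain a set $\mathcal J$ of density one along which they all tend to zero. This is the set in the theorem.

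Any subsequence of $\mathcal J$ has a further subsequence along which
\[
S_{li}(w)=\lim\,\langle a^l,a^i(w,1)\rangle
\]
exists for all real $w$, with $m$th derivative bounded by $v^m$. This follows from the Bernstein bound and the Arzel\`a-Ascoli theorem. By (\ref{local}),
\begin{equation}\label{two}
\langle a^l(\xi,s'),a^i(\xi,s)\rangle\to S_{li}\big(\xi(s-s')\big)\qquad(\xi\in2\pi\mathbb D;\ s,s'\in\mathbb D)\,.
\end{equation}
So the matrix function $S$ is continuous and positive definite, and Bochner's theorem gives
\begin{equation}\label{nu}
S(w)=\int_{-v}^ve^{iwu}\,\nu(du)\,.
\end{equation}
The measure $\nu$ takes values in the positive semidefinite $3\times3$ matrices, and its total mass is the identity. Its support lies in $[-v,v]$ because of the bound on the derivatives. In ordinary hydrodynamics $\nu$ would be concentrated at $u=0,\pm c$. We make no such assumption.

\section{Evaluation of the Stress Correlations on a Ring}

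Suppose that alternative (a) fails, so that $Z=\sup_t\zeta_\infty(t)<\infty$. Fix $M$, and let $\delta$ be the lower limit of $\zeta_N(MN)/M$ along $\mathcal J$. We may assume that $\delta<\infty$. We pass to a subsequence on which $\delta$ is attained and (\ref{two}) holds.

Fix powers of 2, $h\le\eta\le1$, with $v\eta\le1/20$ and $vh\le1/100$. Below, $o(1)$ refers to $N\to\infty$ with everything else fixed. Constants, including those implied by $O(\cdot)$, do not depend on $h$, $M$ or the mode number $n$. For $n\ge1$ and $s\in\mathbb D$ with $|s|\le\eta$, we define
\begin{gather*}
X_s=\frac1N\int_0^{sN}\sum_x\theta_x\hat\tau(t)\,dt\,,\qquad\phi_n^i(s)=Q_{k_n}\big(a^i(sN)\big)\,,\\
W_n(s)=\sum_{i,l}K_{il}\Big[\phi^i_n(s)\overline{\phi^l_n(s)}-\delta_{il}\Big]\,,\qquad
\Psi(w)=\Tr\big[KS(w)KS(w)^\dagger\big]\,.
\end{gather*}
We use $X_s$ for larger $s$ as well. The variables $W_n(s)$ are real and have mean zero. By (\ref{zinf}) and (\ref{ring}),
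\begin{equation}\label{X}
\langle X_s^2\rangle_N\le2sZ/\beta+o(1)\qquad(0<s\le\eta)\,.
\end{equation}
We shall prove that
\begin{align}
\langle W_n(s)W_{n'}(s')\rangle_N&=\delta_{nn'}\Psi\big(2\pi n(s-s')\big)+O(h)+o(1)\,,\label{WW}\\
h^{-1}\langle X_hW_n(s)\rangle_N&=\Psi(2\pi ns)+O\big(n\sqrt h+\sqrt\delta\big)+o(1)\,.\label{XW}
\end{align}
For small $\delta$ these say that the stress behaves as the quadratic form which mode-coupling theory puts in its place. For stochastic dynamics such a statement is known as a second-order Boltzmann-Gibbs principle \cite{GJ}. The proof has three steps.

\paragraph{Replacement by observables of short range.}
Let $R=\lceil2vhN\rceil$ and $k'=k_ns/h$, and put
\[
f=\big(a^i(hN)\big)^{(R)},\qquad q=\pi_{k'}f\,.
\]
Only the terms with $|x|\le R$ contribute to $\pi_{k'}f$. Hence $q$ depends only on the sites in $[-2R,0]$. Both $[q]$ and $[q(hN)]$ are at most $CNe^{6vhN}$, so (\ref{ring}) applies to them. By (\ref{trunc}), $q$ is exponentially close to $a^i(2\pi ns/h,h)$. Therefore (\ref{ring}) and (\ref{local}) give
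\begin{equation}\label{repl}
\|\phi_n^i(s)-Q_{k_n}(q)\|\to0\,,\qquad\|Q_0(q)(hN)-Q_0(q)\|\to0\,.
\end{equation}

We also need higher moments. Let $I$ be a block of between $2R$ and $4R$ consecutive sites, and let $I'$ be the set of sites within distance $R$ of it. For any $k$,
\[
\sum_{x\in I}e^{-ikx}\theta_xq=\sum_{x\in I}e^{-i(k-k')x}D_x\Big(\sum_{x'\in I'}e^{-ik'x'}\theta_{x'}f\Big)\,.
\]
Up to an exponentially small error, the sum in parentheses is the time evolution of a sum of independent variables. By stationarity its $L^p$ norm is at most $C_p\sqrt R$. Burkholder's inequality \cite{Burkholder} states that $\|\sum_xc_xD_xF\|_p\le C_p\|F\|_p$ when $|c_x|\le1$ and $1<p<\infty$. So the same bound holds for the left side.

Dividing the ring into such blocks writes $Q_k(q)$ as a sum of $O(1/h)$ terms of mean zero, each with $L^p$ norm $O(\sqrt h)$. Each term depends only on its own block and the preceding one. It follows that
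\begin{equation}\label{Lp}
\|Q_k(q)\|_p\le C_p\quad\text{for all }k\in2\pi\mathbb Z/N\,.
\end{equation}
It also follows that every joint fourth cumulant of such variables, their conjugates and the $\phi_0^i=Q_0(a^i)$ is $O(h)$.

The $\phi^i_n(s)$ are bounded in every $L^p$ by stationarity. By interpolation, the limits (\ref{repl}) therefore hold in $L^4$. The fourth moments of the $\phi^i_n(s)$ then obey Wick's rule up to $O(h)+o(1)$. Their covariances are given by (\ref{ring}) and (\ref{two}), and vanish unless the wave numbers cancel. This proves (\ref{WW}).

\paragraph{Passage to zero wave number.}
Let $q$ and $q'$ be the observables just constructed for the indices $i$ and $l$, with the same $n$ and $s$. Put
\[
\Gamma(k)=\big\langle X_h\,Q_k(q)\overline{Q_k(q')}\big\rangle_N=\sum_xe^{-ikx}\big\langle X_h\,(\theta_xq)\,\overline{q'}\big\rangle_N\,.
\]
By (\ref{repl}), $\langle X_h\phi_n^i(s)\overline{\phi_n^l(s)}\rangle_N=\Gamma(k_n)+o(1)$. By (\ref{X}) and (\ref{Lp}), $|\Gamma(k)|\le C\sqrt h$ at every allowed wave number.

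Replacing $\hat\tau(t)$ in $X_h$ by its truncation to $[-R,R]$ makes an exponentially small error. Each term of $\Gamma$ is then the average of a product of three factors of mean zero, each depending on $2R+1$ consecutive sites. The average vanishes if one factor shares no site with the other two, so only $|x|\le4R$ contributes. We are left with a trigonometric polynomial of degree $4R$.

Every real $k$ is within $\pi/N$ of an allowed one, and $4\pi R/N\le1/2$. Bernstein's inequality thus shows that the supremum of this polynomial is at most twice its maximum over the allowed wave numbers. A second application gives
\begin{equation}\label{k0}
|\Gamma(k_n)-\Gamma(0)|\le Ck_nR\sqrt h+o(1)\le Cnh^{3/2}+o(1)\,.
\end{equation}

\paragraph{Averaging over many circuits of the ring.}
Let $F_0=Q_0(q)\overline{Q_0(q')}$, so that $\Gamma(0)=\langle X_hF_0\rangle_N$. The $L^4$ form of (\ref{repl}) gives $\|F_0(hN)-F_0\|\to0$. By stationarity and the triangle inequality, $\|F_0(mhN)-F_0\|\to0$ for every fixed integer $m$. This holds even when $mhN$ is so large that the light cone has wrapped around the ring. We may therefore shift $X_h$ in time by $mhN$ without changing $\Gamma(0)$ by more than $o(1)$. Averaging over $0\le m<M/h$ gives
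\[
h^{-1}\Gamma(0)=M^{-1}\langle X_MF_0\rangle_N+o(1)\,.
\]
Let $Y_N$ be the microcanonical value of $\sum_x\theta_x\hat\tau$. It is conserved, and $J_N=\sum_x\theta_x\hat\tau-Y_N$. By (\ref{GK}),
\[
\|M^{-1}X_M-Y_N\|^2=\frac{2\,\zeta_N(MN)}{\beta M}\to\frac{2\delta}\beta\,.
\]
Together with (\ref{Lp}) this yields
\begin{equation}\label{long}
h^{-1}\Gamma(0)=\langle Y_NF_0\rangle_N+O(\sqrt\delta)+o(1)\,.
\end{equation}

The remaining average is static. Appendix A shows that $Y_N-Y\to0$ in probability, where
\begin{equation}\label{Y}
Y=\frac12\sum_{b,b'}K_{bb'}\big(\phi_0^b\phi_0^{b'}-\delta_{bb'}\big)\,.
\end{equation}
Now $Y_N$ is a conditional expectation of $X_\eta/\eta$, so by (\ref{X}) it is bounded in $L^2$. The convergence therefore holds in $L^{3/2}$. Since $F_0$ is bounded in $L^3$, we may replace $Y_N$ by $Y$. Wick's rule, with $\langle\phi_0^bQ_0(q)\rangle_N\to S_{bi}(2\pi ns)$, then gives
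\[
\langle Y_NF_0\rangle_N=\sum_{b,b'}K_{bb'}S_{bi}(2\pi ns)\overline{S_{b'l}(2\pi ns)}+O(h)+o(1)\,.
\]
We combine this with (\ref{k0}) and (\ref{long}), multiply by $K_{il}$ and sum over $i$ and $l$. The result is (\ref{XW}).

\section{Divergence of the Bulk Viscosity}

We test the integrated stress against
\[
F=h\sum_s\sum_{n=1}^{n_0}W_n(s)\,,\qquad s=0,h,\dots,\eta-h\,.
\]
The variable $X_\eta$ is a sum of $\eta/h$ time shifts of $X_h$. Hence (\ref{WW}) and (\ref{XW}) give $\langle F^2\rangle_N$ and $\langle X_\eta F\rangle_N$ in terms of the same Riemann sum. We insert them into $\langle X_\eta^2\rangle_N\ge2\langle X_\eta F\rangle_N-\langle F^2\rangle_N$, and let first $N\to\infty$ and then $h\to0$. With (\ref{X}) we obtain
\begin{equation}\label{ineq}
\frac{2\eta Z}\beta\ge\sum_{n=1}^{n_0}\Sigma_n-Cn_0\sqrt\delta\,,\qquad
\Sigma_n=\int_0^\eta\!\!\int_0^\eta\Psi\big(2\pi n(s-s')\big)\,ds\,ds'\,.
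\end{equation}

By (\ref{nu}),
\[
\Sigma_n=\iint\Big|\int_0^\eta e^{2\pi ins(u-u')}ds\Big|^2\,\Tr\big[K\nu(du)K\nu(du')\big]\,.
\]
The measure here is nonnegative, because $K\nu(du)K$ and $\nu(du')$ are both positive semidefinite. Divide $[-v,v]$ into $n$ equal intervals $I$, and keep only the pairs $u,u'$ which lie in the same interval. For these $n\eta|u-u'|\le1/2$, so the modulus of the time integral is at least $2\eta/\pi$. The Cauchy-Schwarz inequality for the three eigenvalues of $\nu(I)^{1/2}K\nu(I)^{1/2}$ gives
\[
\Tr[K\nu(I)K\nu(I)]\ge\tfrac13\big(\Tr[K\nu(I)]\big)^2\,.
\]
The $n$ numbers $\Tr[K\nu(I)]$ add up to $\Tr K=\Theta$, so their squares add up to at least $\Theta^2/n$. Whatever the distribution of velocities may be, then,
\begin{equation}\label{harm}
\Sigma_n\ge\frac{4\eta^2\Theta^2}{3\pi^2\,n}\,.
\end{equation}
Summing over $n$ in (\ref{ineq}), we find
\begin{equation}\label{final}
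\frac{2\eta Z}\beta+Cn_0\sqrt\delta\ \ge\ \frac{4\eta^2\Theta^2}{3\pi^2}\ln n_0\qquad\text{for every }n_0\,.
\end{equation}
Choose $n_0$ so that the right side exceeds $2\eta Z/\beta+1$. Then $\delta\ge(Cn_0)^{-2}$. Neither $C$ nor $n_0$ depends on $M$, so this is alternative (b).

Finally, suppose that $Z<\infty$ and that the energy current has zero Drude weight. By (\ref{cons}), $Aa^i$ is the sequence $-N^{-1}\pi_0\int_0^Nj^i$. The contributions of $\hat\tau$ and $\hat\jmath$ to it tend to zero, so $A$ maps the span of the three $a^i$ into itself. By (\ref{euler}) we may then choose the subsequence in section 5 so that each $a^i(\xi,s)$ converges to an element of that span.

In this case $F_0$ is within $o(1)$ of a function of the three conserved totals. Hence $\langle X_hF_0\rangle_N=h\langle Y_NF_0\rangle_N+o(1)$ directly, with no averaging over circuits. Equations (\ref{long}) and (\ref{final}) then hold without the terms in $\delta$, which is impossible for large $n_0$. So zero Drude weight implies (a), and the theorem is proved.

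\section{Conclusions}

The main points are as follows.

\begin{enumerate}
\item For chains of bounded stiffness with $m_{HH}\ne2m_{+-}$, the bulk viscosity is unbounded in the sense of (\ref{main}). This confirms one of the central conclusions of \cite{LNG} on the basis of the Hamiltonian dynamics alone. The divergence is found in periodic boundary conditions, on time scales only slightly longer than the time sound takes to cross the system. Such times were reached in those simulations.

\item The viscosity of the infinite chain can stay bounded only if heat transport is ballistic. In particular, a chain with $\Theta\ne0$ and a finite thermal conductivity would have $\zeta_\infty$ unbounded.

\item Mode-coupling theory usually needs sharp sound and heat peaks. The bound (\ref{harm}) needs only a coupling of finite rank and nonzero trace. Even peaks which spread ballistically give a divergent harmonic series.
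\end{enumerate}

Several questions remain open. We have not found the exponent of the divergence, and we have not determined the limit of the bulk Prandtl number. We have not excluded the case in which (b) holds without (a). Doing so appears to require information about hidden conserved quantities.

The cubic-plus-quartic potential is covered only with a cutoff on its stiffness, although the cutoff may be placed as far out as one wishes. Our argument uses the strictly linear light cone (\ref{cone}). The propagation bounds known for quartic chains carry logarithmic corrections (see \cite{Butta} for a quartic on-site potential), and section 4 does not tolerate them.

\appendix

\section{The microcanonical stress}

Equation (\ref{Y}) is the fluctuating form of the finite size correction of Lebowitz, Percus and Verlet \cite{LPV}. We prove it by the usual method for local limit theorems. Let $\chi(\lambda)=\langle e^{i\lambda\cdot a}\rangle$ and $\psi(\lambda)=\langle\hat\tau e^{i\lambda\cdot a}\rangle$.

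We first show that $|\chi|^5$ is integrable. In variables $(\lambda_1,\lambda_2,\lambda_3)$ conjugate to $(r,p,e)$, the modulus of $\chi$ is a product of two factors. The factor coming from $r$ depends on $\lambda_1$ and $\lambda_3$. It is at most one, and by Plancherel's theorem its square has an integral over $\lambda_1$ which is independent of $\lambda_3$. The factor coming from $p$ is
\[
(1+T^2\lambda_3^2)^{-1/4}\exp\Big[-\frac{T\lambda_2^2}{2(1+T^2\lambda_3^2)}\Big]\,.
\]
Integrating its fifth power over $\lambda_2$ leaves $C(1+T^2\lambda_3^2)^{-3/4}$, which is integrable. Thus a sum of five copies of $a$ has a bounded density. It follows that $\sup_{|\lambda|>\varepsilon}|\chi|<1$ for every $\varepsilon>0$.

Let $g_N$ be the density of $\phi_0$, and regard $Y_N$ as a function of $\phi_0$. The Fourier transforms of $g_N$ and $Y_Ng_N$ are
\[
\chi(\lambda/\sqrt N)^N\qquad\text{and}\qquad N\psi(\lambda/\sqrt N)\,\chi(\lambda/\sqrt N)^{N-1}\,.
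\]
Since $\hat\tau$ is orthogonal to $1$ and to the $a^i$, we have $\psi(\lambda)=-\frac12\lambda\cdot K\lambda+O(|\lambda|^3)$. The transforms therefore converge pointwise to $e^{-|\lambda|^2/2}$ and $-\frac12\lambda\cdot K\lambda\,e^{-|\lambda|^2/2}$.

For small $\varepsilon$ and $|\lambda|\le\varepsilon\sqrt N$ they are bounded by $C(1+|\lambda|^2)e^{-|\lambda|^2/4}$. Their integrals over the remaining region are exponentially small. So they converge in $L^1$, and by inversion $g_N\to g$ and $Y_Ng_N\to Yg$ uniformly, where $g$ is the standard Gaussian density. Hence $Y_N-Y\to0$ uniformly on bounded sets of $\phi_0$, and so in probability.

Next, $Y_N/\sqrt N$ is a conditional expectation of $Q_0(\hat\tau)$, and is thus bounded in $L^4$. It tends to zero in probability, so $\langle Y_N^2\rangle_N=o(N)$. We also have
\[
\Big\langle\Big(\int_0^tJ_N\Big)^2\Big\rangle_N=N\Big\|Q_0\Big(\int_0^t\hat\tau\Big)\Big\|^2-t^2\langle Y_N^2\rangle_N\,.
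\]
With (\ref{ring}) this proves that $\zeta_\infty(t)$ exists and is given by (\ref{zinf}).

\section{The amplitude at low temperature}

Let $V$ be smooth and let $V(r)+Pr$ have a unique, nondegenerate, global minimum. Laplace's method gives an asymptotic series in $T$ for the Gibbs free energy, and this series may be differentiated term by term. Write $\Omega=\sqrt{V''}$, and $V_3$ and $V_4$ for the next two derivatives of $V$. The Legendre transform to fixed length is
\[
V(\ell)-T\ln\frac{2\pi T}{\Omega}+T^2\Big(\frac{V_4}{8\Omega^4}-\frac{V_3^2}{12\Omega^6}\Big)+O(T^3)\,,
\]
with all derivatives evaluated at $\ell$. In terms of $\vartheta=e^{\ent-1}/2\pi$, the internal energy is therefore
\[
\epsilon(\ell,\ent)=V+\vartheta\Omega+\vartheta^2b+O(\vartheta^3)\,,\qquad b=\frac{V_4}{8\Omega^2}-\frac{V_3^2}{12\Omega^4}\,.
\]
We use $T=\epsilon_\ent$ and $T^2c_P/c^2=T^3/(\epsilon_{\ell\ell}\epsilon_{\ent\ent}-\epsilon_{\ell\ent}^2)$ to get
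\[
\ln\frac{T^2c_P}{c^2}=2\ln\vartheta+\vartheta\Big(\frac{2b}\Omega-\frac{\Omega''}{\Omega^2}+\frac{\Omega'^2}{\Omega^3}\Big)+O(\vartheta^2)\,.
\]
Inserting the derivatives of $\Omega$, and differentiating at fixed $\vartheta$, gives
\begin{equation}\label{lowT}
\Theta=\frac{T^2}\Omega\frac d{d\ell}\Big(\frac{V_3^2}{3\Omega^5}-\frac{V_4}{4\Omega^3}\Big)+O(T^3)
=\frac{3T^2}{4\Omega}\big(z^{1/2}z''\big)'+O(T^3)\,,
\end{equation}
where $z=(V'')^{-1/3}$.

Suppose that $0<\inf V''\le\sup V''<\infty$. Then every $\ell$ is the minimum for some $P$, and $z$ lies between two positive constants. If $\Theta$ vanished identically, $z^{1/2}z''$ would be constant. The function $z$ would then be convex or concave on the whole line. Being bounded it would be constant, and $V$ would be quadratic. For any other $V$, therefore, $\Theta$ is a real analytic function of $(T,P)$ which is not identically zero. Its zeros form a closed set of measure zero.

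For $V=\alpha r^3/3+r^4/4$ at $P=0$, the minimum is at $r=-\alpha$, where $\Omega=|\alpha|$, $V_3=-4\alpha$ and $V_4=6$. Rescaling $r$ turns large $|\alpha|$ at $T=1$ into the low temperature $\alpha^{-4}$ at $|\alpha|=1$. Equation (\ref{lowT}) gives
\[
\Theta=\frac{85}{3\alpha^5}\,\big[1+O(\alpha^{-4})\big]\,.
\]
As $\Theta$ is analytic for all real $\alpha$, it has only finitely many zeros.

Finally, replace $V$ outside $[-r_*,r_*]$ by its second order Taylor polynomials at the end points. For large $r_*$ the new potential satisfies (\ref{V}). The moments which make up $\Tr K$ converge as $r_*\to\infty$, by dominated convergence. A nonzero $\Theta$ therefore stays nonzero for every sufficiently large cutoff.

\end{document}
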